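\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Kl}{K^{\mathrm{long}}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The finite symmetry groups of highly connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite group $G$ is the symmetry group of a closed $k$-connected manifold in every dimension $n\geq 8k+8$. That is, $G$ acts, and every finite group acting effectively by homeomorphisms is isomorphic to a subgroup of $G$. Further symmetry is excluded by comparing the nonequivariant and fixed-point specializations of equivariant cohomology. As an application, we realize any two finite groups as the fundamental group and the symmetry group of a single manifold.
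\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a manifold has a large fundamental group, that group often decides which finite groups can act. The standard example is a closed hyperbolic manifold $M$ of dimension at least 3. By a theorem of Borel \cite{Borel} and Mostow rigidity, every finite group $H$ acting effectively on $M$ has an embedding
\begin{equation}\label{eqn:classical}
 H\hookrightarrow \operatorname{Out}(\pi_1M)\cong\operatorname{Isom}(M).
\end{equation}
Call a finite group $G$ \emph{the symmetry group} of a closed manifold if $G$ acts effectively and every finite group that acts effectively is isomorphic to a subgroup of $G$. Actions are only assumed to be continuous. Kojima \cite{Kojima} in dimension 3, and Belolipetsky and Lubotzky \cite{BL} in all higher dimensions, showed that every finite group occurs on the right of (\ref{eqn:classical}), and hence is a symmetry group.

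Which finite groups are symmetry groups of simply connected manifolds? Which remain if the first $k$ homotopy groups must vanish? The argument behind (\ref{eqn:classical}) says nothing here, but our main theorem shows that the answer is the same, in a range of dimensions that does not depend on the group. We write $\Homeo(M)$ for the group of all homeomorphisms of $M$, whether or not they preserve orientation.

\begin{thmA}
Let $G$ be a finite group, let $k\geq1$, and let $n\geq 8k+8$. There is a closed, smooth, $k$-connected $n$-manifold $M$ with a free smooth action of $G$ such that
\[
 \Homeo(M)=\Gamma\rtimes G\qquad\text{with $\Gamma$ torsion-free.}
\]
In particular, a compact Lie group acts effectively on $M$ if and only if it is isomorphic to a subgroup of $G$.
\end{thmA}

Thus every $G$-invariant Riemannian metric on $M$ has isometry group exactly $G$, and no metric has a larger one. By passing to quotients, we can also prescribe a finite fundamental group together with the symmetry group.

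Earlier work on simply connected manifolds concerns groups of order at most 2. Raymond and Schultz \cite[p.~260]{BH} asked whether the trivial group occurs; see \cite{PuppeSurvey} and \cite[\S8]{Mundet} for surveys. Puppe \cite{Puppe95} found simply connected 6-manifolds with no orientation-preserving periodic map other than the identity. Olbermann \cite{Olbermann} constructed orientation-reversing involutions on many simply connected spin 6-manifolds. Kreck \cite{Kreck} found nonsmoothable 6-manifolds with no nontrivial finite group action having equivariant tubular neighborhoods. We know of no earlier simply connected manifold with symmetry group of order greater than 2, and of no earlier 2-connected example for any group.

There is also a homotopy-theoretic version of the problem. Costoya and Viruel \cite{CV} realized every finite group by the self-equivalences of a rational space, and with M\'endez \cite{CMV} they obtained highly connected spaces. Like them, we follow Frucht \cite{Frucht} in encoding the group combinatorially, and we then turn the combinatorics into an algebra. Controlling self-equivalences is not enough for us, however, because a periodic homeomorphism can be homotopic to the identity.

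To exclude such homeomorphisms we use an argument resembling the one Costenoble and Hudson used in \cite{CH} to calculate the $C_2$-cohomology of $BU(2)$. They propose a presentation and prove it free over the cohomology of a point by resolving its ambiguities, in the sense of Bergman \cite{Bergman}. They then identify it by checking that one basis serves both nonequivariantly and on the fixed set. Our argument runs in the opposite direction. For an unknown action that is trivial on cohomology, we first show that the equivariant cohomology is free. Its ambiguities must then resolve, and this restricts its relations enough to determine the dimension of the fixed set. Borel cohomology suffices for this direction, so we do not need the extended grading of \cite{CH}. The description of the cohomology of a fixed set as a deformation, and its use to exclude actions, are due to Puppe \cite{Puppe78,Puppe95}.

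High connectivity brings a difficulty of its own. A ring generated in one high degree can be regraded to have much smaller top degree, so even a rigid ring of this kind leaves room for a small fixed set. We therefore use generators of several degrees and make the top class a product in two different lengths. We do not try to prove this ring rigid, as the criterion in \cite[Theorem~1]{PuppeSurvey} would require. We show instead that, however it is deformed and regraded, its top degree remains a multiple of $n$.

We do not expect the bound $8k+8$ to be optimal, and we do not address the classification of the actions up to conjugacy.

In \S\ref{sec:filtration} we recall the filtration on the cohomology of a fixed set. We define our ring in \S\ref{sec:ring}, using a configuration built in Appendix~\ref{app:config}, and realize it by a free $G$-manifold in \S\ref{sec:realization}. Its automorphisms and derivations are the subject of \S\ref{sec:aut}. In \S\ref{sec:fixed} we find the form of the relations in a deformation, leaving the check of the ambiguities to Appendix~\ref{app:ambiguities}. In \S\ref{sec:grading} we determine the possible top degrees. Theorem~A is restated and proved in \S\ref{sec:main}, together with its application to quotients.

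\section{A useful filtration}\label{sec:filtration}

All our rings are graded commutative. By a \emph{derivation} we mean a homogeneous linear map $\theta$ with $\theta(ab)=\pm\theta(a)b\pm a\theta(b)$, where the signs depend only on degrees. We use \v Cech cohomology, because fixed sets may be wild.

\begin{definition}
Let $A$ be a finite-dimensional graded algebra over a field. An \emph{admissible deformation} of $A$ is a nonnegatively graded algebra $B$ with $B^0$ reduced, together with an exhaustive multiplicative filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ and an isomorphism $\gr B\cong A$. In odd characteristic we also require that each $F_j$ be the sum of its even and odd parts and that $F_j/F_{j-1}$ have the parity of $j$.
\end{definition}

No other relation between the grading of $B$ and its filtration is assumed. The following is Puppe's observation; compare \cite[\S2]{PuppeSurvey}.

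\begin{proposition}\label{prop:filtration}
Let a group $C$ of prime order $p$ act nontrivially on a closed, connected, orientable $n$-manifold $M$. Suppose that $C$ acts trivially on $H^*(M;\F_p)$ and that this ring has no nonzero derivation of negative degree. Then $B=H^*(M^C;\F_p)$ is an admissible deformation of $H^*(M;\F_p)$, and $B^j=0$ for $j\geq n$.
\end{proposition}

\begin{proof}
The spectral sequence of the Borel construction has $E_2=H^*(BC)\otimes H^*(M)$. Each $H^r(BC)$ has dimension one, so a first nonzero differential $d_r$ would give a nonzero derivation of $H^*(M)$ of degree $1-r$. Hence the spectral sequence collapses, and $H_C^*(M)$ is free over $H^*(BC)$ on lifts of a homogeneous basis of $H^*(M)$.

If $p=2$, write $H^*(BC)=\F_2[t]$ and let $R=H^*_C(M)$. If $p$ is odd, write $H^*(BC)=\F_p[s,t]/(s^2)$ with $|t|=2$ and let $R=H_C^*(M)/(s)$. In both cases $R$ is free over $\F_p[t]$. The localization theorem \cite[Theorem~4.2]{Quillen} says that, for a compact $C$-space, restriction to the fixed set becomes an isomorphism in Borel cohomology once $t$ is inverted. Therefore
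\[
 R/(t)\cong H^*(M)\qquad\text{and}\qquad R/(t-1)\cong B.
\]
Let $F_j$ be the image of $R^{\leq j}$ in $B$. It has as a basis the lifts of degree at most $j$, so $\gr B\cong R/(t)$. The parity condition holds for odd $p$ because $|t|=2$. The ring $B^0$ consists of locally constant functions, so it is reduced.

Finally, duality gives $B^j\cong H_{n-j}(M,M\smallsetminus M^C)$. This vanishes for $j\geq n$ because $M$ is connected and $M^C\neq M$.
\end{proof}

\section{The proposed ring}\label{sec:ring}

Fix $G$, $k$, and $n$ as in Theorem~A. Put $d=k+1$ and $c=\lfloor d/2\rfloor$, and write
\[
 n=\ell d+c+e\qquad\text{with } 0\leq e<d.
\]
Then $\ell\geq7$. Our generators will have degrees between $d$ and $d+c$. Note that $d+c<2d$ and $2(d+c)\leq 3d$.

\subsection{Types}
A \emph{type} is a list of integers in $[d,d+c]$ with sum $n$. It is \emph{long} if it has $\ell$ entries and \emph{short} if it has $\ell-1$. For example, when $k=1$ and $n=16$, the long type is $(2,2,2,2,2,3,3)$ and the short type is $(2,2,3,3,3,3)$, up to order.

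\begin{lemma}\label{lem:types}
There is a short type. Every $a\in[d,d+c]$ is an entry of a long type having another entry equal to $d$. If a function $\omega\colon\{d,\dots,d+c\}\to\Z$ has the same sum $\nu$ over every long type and over some short type, then $n$ divides $\nu$.
\end{lemma}

\begin{proof}
Since $d\leq 2c+1$, we have $0\leq n-(\ell-1)d\leq 5c+1\leq(\ell-1)c$, so a short type exists. Write $e=e_1+e_2$ with $0\leq e_1,e_2\leq c$. We obtain long types by adding $d$ to each entry of
\[
 (i,c-i,0,e_1,e_2,0,\dots,0)\quad\text{or}\quad(i-1,c-i,1,e_1,e_2,0,\dots,0),
\]
where $0\leq i\leq c$ in the first list and $1\leq i\leq c$ in the second. The first list gives the second claim. Comparing the two gives
\[
 \omega(d+i)-\omega(d+i-1)=\omega(d+1)-\omega(d),
\]
so $\omega(a)=\omega_1a+\omega_0$ with $\omega_0,\omega_1\in\Z$. Then $\nu=\omega_1n+\ell\omega_0=\omega_1n+(\ell-1)\omega_0$, so $\nu=\omega_1n$.
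\end{proof}

\subsection{Configurations}
Choose a finite $d$-dimensional simplicial complex with fundamental group $G$ and $(d-1)$-connected universal cover. Wedge it with two $d$-spheres, embed the result in $\mathbb{R}^{n+1}$, and let $Y$ be the boundary of a smooth regular neighborhood. Then $Y$ is stably parallelizable and $\pi_1Y=G$. By general position and duality, its universal cover $\tilde Y$ is $(d-1)$-connected, with free homology concentrated in degrees $0$, $d$, $n-d$, and $n$.

Let $U=H^d(\tilde Y;\Z)$, so that $U^\vee=H_d(\tilde Y;\Z)$. Fix a basis $\{\eta_i\}$ of $U^\vee$; it has at least two elements. Building $U$ into the ring is what makes the dimension independent of $G$.

\begin{definition}
A \emph{configuration} consists of finitely many \emph{points} and \emph{blocks}. Each point has a degree in $[d,d+c]$. There is a distinguished point $*$ of degree $d$, and the other points are \emph{ordinary}. A block is a set of points partitioned into ordered \emph{slots}. A slot is either one point or a pair of ordinary points of equal degree, which are then called \emph{twins}. The degrees of the slots of a block must form a long or a short type. Each block $E$ containing $*$ carries a primitive element $\eta_E\in U^\vee$.
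\end{definition}

Two points are \emph{apart} if they are distinct and lie in no common block. The \emph{incidence graph} has the points and blocks as vertices, with each block joined to its points. We prove the following in Appendix~\ref{app:config}.

\begin{proposition}\label{prop:config}
There are configurations, with arbitrarily many points, having the following properties. The group $G$ acts freely on the ordinary points and on the blocks, preserving degrees and ordered slots, with $\eta_{gE}=g\eta_E$. Moreover:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} The incidence graph has no cycle of length at most $8$.
\item\label{C2} Each ordinary point has a twin, and is a slot by itself in four long blocks that miss $*$. Blocks containing $*$ or twins are long, and no block contains both. Each $\eta_E$ is carried by at least four blocks. Every $\eta_i$, and every $\eta_i+\eta_j$ with $i\neq j$, occurs as some $\eta_E$.
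\item\label{C3} For each point $x$, the ordinary points apart from $x$ form a connected graph, where two are adjacent if they lie in different slots of a block.
\item\label{C4} There is a short block. Each short block lies in a set of ordinary points that contains a block of every long type and in which any two points of equal degree are joined by a chain of twins.
\item\label{C5} Every permutation of the ordinary points that preserves degrees, twins, and the family of sets $E\smallsetminus\{*\}$ with $E$ long is given by an element of $G$.
\end{enumerate}
\end{proposition}

Fix such a configuration. By \ref{C1}, two blocks share at most one point, and points that pairwise share blocks all lie in a single block.

\subsection{Generators and relations}
Let $V=\bigoplus_xV_x$, where $V_*=U$ and $V_x=\Z x$ for ordinary $x$, graded by the degrees of the points. The \emph{support} of $v\in V$ is the set of points at which it has a nonzero component. Write $x^\vee$ for the coordinate form of an ordinary point $x$. Each slot of a block $E$ has an associated linear form on $V$:
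\[
 x^\vee\ \text{ for }\{x\},\qquad x^\vee+y^\vee\ \text{ for }\{x,y\},\qquad \eta_E\ \text{ for }\{*\}.
\]

Let $N_E$ be the product of one sphere for each slot of $E$, of dimension equal to the degree of the slot, and let $\Lambda_E=H^*(N_E;\Z)$. Let $S$ be the tensor algebra on $V$ modulo graded commutativity. Define a ring map $\pi_E\colon S\to\Lambda_E$ by sending $v\in V$ to the combination of the spherical generators whose coefficients are the values of the slot forms on $v$. Besides degree, both rings are graded by \emph{length} as words in their generators. We write $S_j$ and $\Lambda_{E,j}$ for the parts of length $j$.

\begin{definition}
Let $f\colon S\to\Z$ be given by $f(a)=\sum_E\langle\pi_E(a),[N_E]\rangle$, and let
\[
 A=S/\{a\mid f(aS)=0\}.
\]
\end{definition}

For each slot, choose an element of $V$ supported on it on which its form is 1. A \emph{reduced monomial} is $1$, an element of a fixed homogeneous basis of $V$, or the ordered product of the elements chosen for two or more slots of one block. A reduced monomial of the last kind is killed by $\pi_E$ for every other block $E$.

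For the rest of this section we extend scalars to an arbitrary field $\F$ without changing notation, and form $A$ from $S$ and $f$ over $\F$.

\begin{lemma}\label{lem:monomials}
The kernel $K$ of $S_2\to\bigoplus_E\Lambda_{E,2}$ is spanned by the following products $vw$:
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} $v\in V_x$ and $w\in V_y$, where $x$ and $y$ are apart;
\item\label{R2} $v$ and $w$ lie in the same $V_x$, or are twins;
\item\label{R3} $v$ is supported on one slot of a block and killed by its form, and $w$ is an ordinary point in another slot of that block.
\end{enumerate}
For $j\geq2$ we have $(S/(K))_j\cong\bigoplus_E\Lambda_{E,j}$, with basis the reduced monomials of length $j$. The reduced monomials of length at most $3$ are linearly independent in $A$.
\end{lemma}

\begin{proof}
The listed products lie in $K$. Consider a product of $j\geq2$ elements, each lying in some $V_x$. Modulo \ref{R1} and \ref{R2}, it vanishes unless its points lie in distinct slots of one block. In that case \ref{R3} turns it into a multiple of a reduced monomial. The reduced monomials of length $j$ map to a basis of $\bigoplus_E\Lambda_{E,j}$, which proves the first two claims.

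Suppose that a combination $a$ of reduced monomials of length at most 3 vanishes in $A$. Every block $E$ has at least six slots, so pairing $a$ with the reduced monomials of $E$ of length at least 2 shows that $\pi_E(a)=0$. The slot forms span $V^\vee$ by \ref{C2}, so $a=0$.
\end{proof}

The first two claims apply equally to the long blocks alone, and we write $\Kl$ for the corresponding kernel. Let $f_\ell$ be the restriction of $f$ to $S_\ell$; only long blocks contribute to it. Pairing with reduced monomials gives
\begin{equation}\label{eqn:Klong}
 \Kl=\{a\in S_2\mid f_\ell(aS_{\ell-2})=0\}.
\end{equation}

\begin{lemma}\label{lem:test}
Let $x$ be in the support of $v\in V$, and let $Z$ be a set of at most three points other than $x$. There is a product $\mu$ of $\ell-1$ ordinary points, each apart from every point of $Z$, with $f(v\mu)\neq0$.
\end{lemma}

\begin{proof}
By \ref{C2}, there are four long blocks in which $\{x\}$ is a slot whose form is nonzero on $v$ and in which all other points are ordinary. For $y\in Z$, at most one of them contains a point other than $x$ that is not apart from $y$. Otherwise there would be two paths of length at most 4 from $x$ to $y$, contrary to \ref{C1}. So one of the four blocks has all its other points apart from $Z$. Let $\mu$ be the product of one point from each of its other slots.
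\end{proof}

\section{Realization of the proposed ring}\label{sec:realization}

\begin{proposition}\label{prop:realization}
The ring $A$ is torsion-free, and it is the integral cohomology ring of a closed, smooth, stably parallelizable, $k$-connected $n$-manifold $M$ with a free smooth $G$-action.
\end{proposition}

\begin{proof}
Let $\bar N$ be the connected sum of $Y$ with one $N_E$ for each $G$-orbit of blocks. It is stably parallelizable. Its universal cover $N$ is the connected sum of $\tilde Y$ with all the $N_E$, and is $(d-1)$-connected. Each slot $s$ of each block gives a spherical class $[s]\in H_*(N)$.

For each ordinary point $x$, choose a block having $\{x\}$ as a slot, and write $[x]$ for the class of that slot. Make these choices $G$-equivariantly. For every slot $s$ not chosen, say of the block $E$, put
\[
 \kappa_s=[s]-\sum_{x\in s}[x]\quad\text{if } s\neq\{*\},\qquad
 \kappa_s=[s]-\eta_E\quad\text{if } s=\{*\}.
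\]
These classes are spherical, and $G$ permutes them freely. Together with the $[x]$ and the $\eta_i$, they form a basis of the homology of $N$ in degrees strictly between $0$ and $2d$. The cohomology classes in those degrees that vanish on all $\kappa_s$ form a copy of $V$, embedded by
\[
 v\mapsto v_*+\sum_E\pi_E(v),
\]
where $v_*\in U$ is the component of $v$ at $*$. Since $U\cdot U=0$, evaluating products of these classes on $[N]$ gives $f$.

Represent one $\kappa_s$ from each orbit by a sphere in $\bar N$. These spheres have dimensions less than $n/2$, so we may embed them disjointly and perform framed surgery on them \cite[\S\S5--6]{KM}. Let $W$ be the universal cover of the trace, and let $M$ be its other end. Then $M$ is stably parallelizable and $G$ acts freely on it. The manifold $W$ is obtained from $N$ by attaching handles along all the $\kappa_s$, and from $M$ by attaching handles of index at least $n-d-c$. Hence $W$ and $M$ are $(d-1)$-connected.

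The boundary map $H_{*+1}(W,N)\to H_*(N)$ is split injective, so restriction identifies $H^*(W)$ with the subring
\[
 \Z\oplus V\oplus H^{\geq2d}(N)\subset H^*(N).
\]
Under duality, the same boundary map is the composite $H^*(W,M)\to H^*(W)\to H^*(N)$. So the first of these maps is split injective, $H^*(W)\to H^*(M)$ is onto, and $H^*(M)$ is free. By Poincar\'e duality, $H^*(M)$ is the quotient of $H^*(W)$ by the radical of the pairing defined by $[N]$.

The images of the reduced monomials span a complement to $H^{n-d}(\tilde Y)$ in $H^*(W)$. The slot forms generate $V^\vee$ over $\Z$, so each class in $H^{n-d}(\tilde Y)$ pairs with $V$ in the same way as some combination of reduced monomials. Thus $V$ generates $H^*(M)$, and $H^*(M)\cong A$.
\end{proof}

In particular, the pairing on $A$ is unimodular, so the ring formed over $\F$ in \S\ref{sec:ring} is $A\otimes\F$.

\section{Automorphisms and derivations}\label{sec:aut}

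\begin{lemma}\label{lem:lines}
Let $\F$ be algebraically closed. Let $h$ be a linear automorphism of $V\otimes\F$, preserving parity if $\operatorname{char}\F\neq2$, such that $f_\ell\circ h$ is a nonzero multiple of $f_\ell$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $h-1$ strictly raises degree, then $h=1$.
\item If $h$ preserves degree, then it permutes the lines $\F x^\vee$ as an element of $G$ does. If that element is $1$, then all the forms $x^\vee$ and $\eta_E$ are eigenvectors, and twins have equal eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eqn:Klong}), $h$ acts on $S/(\Kl)$. By Lemma~\ref{lem:monomials}, multiplication by $v\in V$ from length $\ell-1$ to length $\ell$ in this ring has rank equal to the number of long blocks with $\pi_E(v)\neq0$. So $h$ preserves the union of the subspaces $V\cap\ker\pi_E$ with $E$ long. These all have codimension $\ell$, so $h$ permutes them. Dually, $h$ permutes the spaces $L_E\subset V^\vee$ spanned by the slot forms of the long blocks.

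By \ref{C1} and \ref{C2}, the nonzero intersections $L_E\cap L_{E'}$ with $E\neq E'$ are exactly the lines $\F x^\vee$ and $\F\eta_E$. Thus $h$ permutes the set $\mathcal L$ of these lines. The slot forms of a block have disjoint supports. It follows that the span of two members of $\mathcal L$ meets $L_E$ in exactly a line not in $\mathcal L$ if and only if they are $\F x^\vee$ and $\F y^\vee$ with $\{x,y\}$ a slot of $E$. Every ordinary point has a twin, so $h$ permutes the lines $\F x^\vee$ among themselves, preserving twins and incidence with long blocks.

In case (a), $x^\vee\circ h$ is $x^\vee$ plus a form on lower degrees, and it is also a multiple of some $y^\vee$. So it equals $x^\vee$. The forms in $U^\vee$ are fixed as well, because $U$ has the lowest degree. Hence $h=1$.

In case (b), the permutation comes from $G$ by \ref{C5}. If it is trivial, $h$ fixes every $L_E$. It then fixes each line $\F\eta_E$, which is the only member of $\mathcal L$ in $L_E$ not of the form $\F x^\vee$. It also fixes the line $L_E\cap(\F x^\vee+\F y^\vee)$ for each slot $\{x,y\}$ of $E$, so twins have equal eigenvalues.
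\end{proof}

\begin{corollary}\label{cor:aut}
Let $\Aut(A)$ be the group of graded automorphisms of the integral ring $A$. There is a homomorphism $\Aut(A)\to G$ such that every element of its kernel has square $1$ and acts trivially on $A\otimes\F_2$.
\end{corollary}

\begin{proof}
An automorphism preserves $V$, which is the part of $A$ in degrees $d$ through $d+c$, and it multiplies $f$ by $\pm1$. Apply Lemma~\ref{lem:lines}(b) over $\mathbb C$ to get the homomorphism. An element of its kernel acts by a sign on each member of the integral basis $\{x^\vee,\eta_i\}$ of $V^\vee$, and $V$ generates $A$.
\end{proof}

\begin{proposition}\label{prop:derivations}
For any field $\F$, every derivation $\theta$ of $A\otimes\F$ of negative degree is zero.
\end{proposition}

\begin{proof}
Let $v\in V_x$. For reasons of degree, $\theta(v)$ lies in $\F$ or in $V$. If $y$ is an ordinary point apart from $x$, then $vy=0$, so $\theta(v)y=\pm v\theta(y)$.

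If $\theta(v)$ has degree 0, then $\theta(y)$ has degree less than $d$ and is a scalar. So $\theta(v)y\in V_x$ and $\theta(v)=0$. If $\theta(v)$ is a nonzero element of $V$, its support contains a point of degree lower than that of $x$. Lemma~\ref{lem:test}, with $Z=\{x\}$, gives $\mu=y\mu'$ with $\theta(v)\mu\neq0$. But $\theta(v)\mu=\pm v\theta(y)\mu'=0$, because $v\mu'=0$. So $\theta$ vanishes on the generators.
\end{proof}

\section{The cohomology of a fixed set}\label{sec:fixed}

In this section and the next, $\F$ is algebraically closed of characteristic $p>0$. We take $V$, $S$, and $A$ over $\F$, and we let $B$ be an admissible deformation of $A$.

Lift a homogeneous basis of $V$ to $B$, respecting parity if $p$ is odd. This gives a surjection $\sigma\colon S\to B$. By Lemma~\ref{lem:monomials}, the images of the reduced monomials of length at most 3 are linearly independent. If $q\in K$ is homogeneous, then $\sigma(q)\in F_{|q|-1}$ and $|q|-1<3d$. So there is a unique expression
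\begin{equation}\label{eqn:relations}
 \sigma(q)=\sigma(\beta(q))+\sigma(\gamma(q)),
\end{equation}
where $\beta(q)$ is a combination of reduced monomials of length 2, $\gamma(q)\in\F\oplus V$, and all terms on the right have degree less than $|q|$.

Our aim is to remove the short terms $\gamma(q)$. If $vw$ and $vw'$ both lie in $K$, then $vww'$ can be reduced in two ways. We show in Appendix~\ref{app:ambiguities} that these ambiguities can be resolved only by a translation. For a linear form $\alpha$ on $V$, supported in even degrees if $p$ is odd, define $\partial_\alpha\colon S_2\to V$ by $\partial_\alpha(vw)=\alpha(v)w+\alpha(w)v$.

\begin{proposition}\label{prop:ambiguities}
Let $r>0$, with $r$ even if $p$ is odd. Let $\phi\colon K\to\F\oplus V$ be linear of degree $-r$, and suppose that
\begin{equation}\label{eqn:overlap}
 \phi(vw)\,w'=(-1)^{|w||w'|}\phi(vw')\,w\quad\text{in }A
\end{equation}
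for all homogeneous $v,w,w'\in V$ with $vw,vw'\in K$. Then $\phi=\partial_\alpha|K$ for a linear form $\alpha$ supported in degree $r$.
\end{proposition}

\begin{corollary}\label{cor:normal}
The lifts can be chosen so that $\gamma=0$.
\end{corollary}

\begin{proof}
Suppose that $\gamma$ lowers degree by at least $r$, as it does for $r=1$, and let $\phi$ be its component of degree $-r$. It is enough to change the lifts so that $\gamma$ lowers degree by at least $r+1$. If $p$ and $r$ are both odd, then $\phi=0$ by parity, so we may exclude that case.

Let $D\subset B$ be the span of the images of the reduced monomials of length 3. Let $L_i$ be the image of the elements of $S$ of length at most 2 and degree at most $i$. By (\ref{eqn:relations}) and linear independence, $D\cap L_i=0$ for all $i$.

We claim that $\sigma$ takes elements of $S_3$ of degree at most $j$ into $D+L_{j-r}$. Indeed, $S_3$ is spanned by reduced monomials and products $qw$ with $q\in K$. We have $\sigma(qw)=\sigma(\beta(q)w)+\sigma(\gamma(q)w)$, and the claim follows by induction on $j$.

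Now take $v$, $w$, and $w'$ as in (\ref{eqn:overlap}), of total degree $j$, and put $\epsilon=(-1)^{|w||w'|}$. Applying $\sigma$ to $(vw)w'=\epsilon(vw')w$ gives
\[
 \sigma\bigl(\gamma(vw)w'-\epsilon\gamma(vw')w\bigr)
 =-\sigma\bigl(\beta(vw)w'-\epsilon\beta(vw')w\bigr).
\]
The left side lies in $L_{j-r}$ and the right side in $D+L_{j-r-1}$. So both lie in $L_{j-r-1}\subset F_{j-r-1}$. Taking the class of the left side in $A^{j-r}$ gives (\ref{eqn:overlap}).

Thus $\phi=\partial_\alpha|K$. Define new lifts by $\sigma'(v)=\sigma(v)-\alpha(v)$. To rewrite (\ref{eqn:relations}) in terms of $\sigma'$, substitute $v+\alpha(v)$ for each generator $v$ in $q-\beta(q)-\gamma(q)$. The part of length 2 is unchanged. The new terms are $\partial_\alpha(q)$, which cancels $\phi(q)$, and terms in $\F\oplus V$ of degree less than $|q|-r$.
\end{proof}

From now on we use such lifts. By induction on degree, $\sigma(S_j)$ is then spanned by the images of the reduced monomials of length $j$. So the ideal $\m$ generated by $\sigma(V)$ satisfies $\m^{\ell+1}=0$. Since $B^0$ is reduced, it follows that $B^0=\F$ and $\m=B^{>0}$. Topologically, this says that the fixed set is connected.

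Let $\lambda\colon B\to B/F_{n-1}\cong\F$ be the projection, normalized by $f$. The pairing $\lambda(ab)$ is nondegenerate because the pairing on $\gr B$ is. Hence $\Ann(\m)$ is a line on which $\lambda$ is nonzero. If $\nu>0$ is the top degree of $B$, then
\begin{equation}\label{eqn:socle}
 \m^\ell\subset\Ann(\m)=B^\nu.
\end{equation}
The form $\lambda\sigma$ on $S$ vanishes in degrees less than $n$ and equals $f$ in degree $n$. Write $\lambda_\ell$ for its restriction to $S_\ell$.

\begin{corollary}\label{cor:cotangent}
The map $\sigma$ induces an isomorphism $V\cong\m/\m^2$.
\end{corollary}

\begin{proof}
It is onto. If $v\neq0$, apply Lemma~\ref{lem:test} to the component of $v$ of highest degree. This gives $\mu\in S_{\ell-1}$ with $\lambda_\ell(v\mu)\neq0$. Since $\m^{\ell+1}=0$, we cannot have $\sigma(v)\in\m^2$.
\end{proof}

\section{Change of grading}\label{sec:grading}

We now compare the grading of $B$ with that of $A$. The result we need is the following.

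\begin{proposition}\label{prop:top}
The top degree $\nu$ of $B$ is a positive multiple of $n$.
\end{proposition}

For $z\in\F^\times$, let $T_z$ be the automorphism of $B$ that multiplies $B^i$ by $z^i$. By Corollary~\ref{cor:cotangent}, it induces automorphisms of $V$ and $S$, which we also call $T_z$. For $a\in S_j$ we have
\begin{equation}\label{eqn:approx}
 T_z\sigma(a)\equiv\sigma(T_za)\pmod{\m^{j+1}}.
\end{equation}
With (\ref{eqn:socle}), this gives $\lambda_\ell\circ T_z=z^\nu\lambda_\ell$. We say that an element has \emph{weight} $i$ if each $T_z$ multiplies it by $z^i$. On $V$ and $S$, \emph{degree} continues to mean the original grading.

\subsection{The long blocks}

\begin{lemma}
The automorphisms $T_z$ of $V$ do not raise degree.
\end{lemma}

\begin{proof}
Write $T_z=\sum_jT_z^{(j)}$, where $T^{(j)}_z$ raises degree by $j$. The matrix entries are Laurent polynomials in $z$, and $T_1=1$. Suppose that $T^{(j)}\neq0$ for some $j>0$. Among such $j$, let $a/b$ be the least value of $\operatorname{ord}_{z=1}(T^{(j)})/j$, with $a$ and $b$ positive integers.

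Let $\delta_\epsilon$ multiply elements of degree $i$ by $\epsilon^{ai}$, and put
\[
 h_\epsilon=\delta_\epsilon^{-1}\,T_{1+\epsilon^b}\,\delta_\epsilon
 =\sum_j\epsilon^{-aj}\,T^{(j)}_{1+\epsilon^b},
 \qquad
 \lambda^\epsilon=\epsilon^{-an}\lambda_\ell\circ\delta_\epsilon.
\]
Both are regular at $\epsilon=0$. There $\lambda^0=f_\ell$, and $h_0-1$ is nonzero and strictly raises degree. From $\lambda^\epsilon\circ h_\epsilon=(1+\epsilon^b)^\nu\lambda^\epsilon$ we get $f_\ell\circ h_0=f_\ell$. This contradicts Lemma~\ref{lem:lines}(a).
\end{proof}

It follows that $T^{(0)}$ is a degree-preserving action of $\F^\times$ on $V$, with $f_\ell\circ T^{(0)}_z=z^\nu f_\ell$. The divisible group $\F^\times$ has no nontrivial homomorphism to $G$. So Lemma~\ref{lem:lines}(b) shows that $T^{(0)}_zx=z^{\omega(x)}x$ for each ordinary point $x$, where $\omega(x)\in\Z$ takes the same value on twins. Evaluating $f_\ell$ on the product of one point from each slot, we get
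\begin{equation}\label{eqn:long}
 \sum_{\text{slots $s$ of $E$}}\omega(s)=\nu\qquad\text{for every long block $E$ that misses $*$.}
\end{equation}

\subsection{The short blocks}
We need the same equation for a short block. The danger is that, in $B$, the products coming from short blocks might be absorbed into longer ones. A count of dimensions rules this out. The use of annihilators of powers of $\m$ to detect shorter products comes from Iarrobino's symmetric decomposition \cite{Iarrobino}.

\begin{lemma}\label{lem:short}
There is a short block $E$ with $\sum_{x\in E}\omega(x)=\nu$.
\end{lemma}

\begin{proof}
Let there be $b$ long blocks and $b'$ short ones, and put $m=\ell-1\geq6$. Let
\[
 J=\{a\in S_2\mid\lambda_\ell(aS_{\ell-2})=0\}.
\]
This space is stable under $T$. Counting reduced monomials gives
\[
 \operatorname{codim}J\leq\dim\sigma(S_{\ell-2})\leq b\binom\ell2+b'm.
\]
Let $\gr J$ be the span of the highest-degree components of the elements of $J$. It has the same dimension as $J$ and is stable under $T^{(0)}$. By (\ref{eqn:Klong}) it lies in $\Kl$, whose codimension in $S_2$ is $b\binom\ell2$. Now $\Kl$ maps onto the sum of the $\Lambda_{E,2}$ with $E$ short. Hence, for some short $E$, the subspace $\pi_E(\gr J)\subset\Lambda_{E,2}$ has codimension at most $m$.

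Order the monomials of $\Lambda_E$ lexicographically. The leading monomials of $\pi_E(\gr J)$ are the edges of a graph on $m$ vertices with at least $\binom m2-m\geq m$ edges. Such a graph is neither a star nor a triangle, so it has two disjoint edges. Thus there are $a,a'\in\gr J$ with $\pi_E(aa')\neq0$. By bilinearity, we may take $a$ and $a'$ to be homogeneous eigenvectors of $T^{(0)}$.

Choose $y_1,\dots,y_{\ell-5}\in E$ with $\pi_E(aa'y_1\cdots y_{\ell-5})\neq0$. This product has degree $n$, and its $T^{(0)}$-weight is $\nu'=\sum_{x\in E}\omega(x)$. There are at least two $y_i$, so no other block contributes to $f$, and $f(aa'y_1\cdots y_{\ell-5})\neq0$.

The action $T$ is diagonalizable and preserves the filtration by degree. So we can find weight vectors $\hat a,\hat a'\in J$ and $\hat y_i\in V$ whose highest-degree components are $a$, $a'$, and $y_i$. Their product $\Pi=\hat a\hat a'\hat y_1\cdots\hat y_{\ell-5}$ has weight $\nu'$ in $S$, and $\lambda\sigma(\Pi)\neq0$.

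It remains to transfer this weight to $B$. The ideal
\[
 I=\m^2\cap\Ann(\m^{\ell-2})
\]
is stable under $T$. It contains $\sigma(J)$, because $\lambda$ is injective on $\m^\ell$ and $\m^{\ell+1}=0$. By its definition,
\[
 I\cdot\m^3\cdot\m^{\ell-5}=0\qquad\text{and}\qquad I\cdot I\cdot\m^{\ell-4}=0.
\]
The second equation shows that $\sigma(\Pi)\in\Ann(\m)=B^\nu$. Together, the two show that the error terms in (\ref{eqn:approx}) contribute nothing when we apply $T_z$ to $\sigma(\Pi)$ one factor at a time. Therefore
\[
 z^\nu\sigma(\Pi)=T_z\sigma(\Pi)=\sigma(T_z\Pi)=z^{\nu'}\sigma(\Pi)
\]
for all $z\in\F^\times$, and $\nu'=\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Apply \ref{C4} to the block of Lemma~\ref{lem:short}. On the resulting set of points, $\omega$ depends only on degree. By (\ref{eqn:long}) and Lemma~\ref{lem:short}, it has sum $\nu$ over every long type and over a short type. Lemma~\ref{lem:types} shows that $n$ divides $\nu$.
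\end{proof}

\section{The symmetries of $M$}\label{sec:main}

We now assemble these results into a more detailed form of Theorem~A.

\begin{theorem}\label{thm:main}
Let $M$ be any closed topological manifold with $H^*(M;\Z)\cong A$. Then the composite
\[
 \Phi\colon\Homeo(M)\to\Aut(A)\to G
\]
has torsion-free kernel $\Gamma$, and every compact Lie group acting effectively on $M$ is isomorphic to a subgroup of $G$. For the manifold of Proposition~\ref{prop:realization}, we have $\Homeo(M)=\Gamma\rtimes G$. For given $G$, $k$, and $n$, these manifolds represent infinitely many homotopy types.
\end{theorem}

\begin{proof}
The cohomology shows that $M$ is connected, orientable, and $n$-dimensional. Suppose that $\Gamma$ has a subgroup $C$ of prime order $p$. By Corollary~\ref{cor:aut}, $C$ acts trivially on $H^*(M;\F_p)=A\otimes\F_p$, whether $p$ is odd or even. By Propositions~\ref{prop:derivations} and~\ref{prop:filtration}, the cohomology of $M^C$ is an admissible deformation of this ring with top degree less than $n$. After extending scalars to $\bar\F_p$, this contradicts Proposition~\ref{prop:top}. So $\Gamma$ is torsion-free.

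It follows that $\Phi$ is injective on every finite subgroup. A compact Lie group of positive dimension has finite subgroups of arbitrarily large order, so it cannot act effectively. If $G$ acts effectively, then $\Phi$ restricts to an automorphism of $G$, which gives the semidirect product. Finally, the rank of $A$ can be made arbitrarily large by Proposition~\ref{prop:config}.
\end{proof}

\begin{corollary}
Let $\pi$ and $H$ be finite groups, let $k\geq1$, and let $n\geq8k+8$. There is a closed smooth $n$-manifold with fundamental group $\pi$, $k$-connected universal cover, and symmetry group $H$.
\end{corollary}

\begin{proof}
Take $M$ as in Theorem~A for $G=\pi\times H$. Then $H$ acts freely on $M/\pi$. Suppose that a finite group $H'$ acts effectively on $M/\pi$. The lifts of its elements form a finite subgroup $\tilde H\subset\Homeo(M)$ with $\tilde H/\pi\cong H'$. The projection $\Gamma\rtimes G\to G$ is injective on $\tilde H$ and is the identity on $\pi$. So $H'$ embeds in $G/\pi=H$.
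\end{proof}

\appendix

\section{Construction of the configuration}\label{app:config}

We prove Proposition~\ref{prop:config} by building a base configuration and then taking $|G|$ copies of it. Short cycles are avoided by a greedy choice, as in the construction of graphs of large girth by Erd\H os and Sachs \cite{ES}.

\subsection*{The base}
Let $m$ be large. For each degree $a\in[d,d+c]$, take ordinary points $(a,1),\dots,(a,4m)$. Say that $(a,i)$ lies in \emph{layer} $\lceil i/m\rceil\in\Z/4$, and put $*$ in layer 1. On the points of each degree, form the tree with edges $\{1,4\}$ and $\{i,i+1\}$ for $2\leq i<4m$. It has three legs of different lengths, so it has no nontrivial automorphism. Its restriction to each layer is connected.

We use the following blocks. Where no type is specified, we choose any long type containing the degree required. All slots not specified will be single ordinary points.
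\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} For each edge of each tree, one long block with that edge as a slot. Its other points lie in the layer of the first endpoint.
\item\label{B2} For each ordinary point $x$, four long blocks with slot $\{x\}$. Their other points lie in the next layer.
\item\label{B3} For each of the forms $\eta_i$ and $\eta_i+\eta_j$ with $i\neq j$, four long blocks in layer 1 that contain $*$ and carry that form.
\item\label{B4} For each layer, each long type, and each $h\in G$, one block of that type in that layer, with its first slot marked by $h$.
\item\label{B5} One short block in layer 1.
\end{enumerate}

With only the specified slots filled, the incidence graph is a forest. The finished graph will have at most $Cm$ edges, where $C$ does not depend on $m$. Choose $\Delta\geq\max(2C,\ell+1)$, independent of $m$ and at least as large as every valence in the forest.

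Fill the remaining slots one at a time. For a slot of $E$, choose a point of the required degree and layer that lies in fewer than $\Delta$ blocks and is at distance more than 8 from $E$. Of the $m$ candidates, the first condition excludes at most $m/2$ and the second at most $\Delta^9$. So the choice is possible when $m>2\Delta^9$, and it creates no cycle of length at most 8.

\subsection*{The copies}
The ordinary points of our configuration are the pairs $(g,x)$, with $g\in G$ and $x$ an ordinary point of the base. Those with a given $g$ form a \emph{sheet}. There is still only one point $*$. For each base block $E$ and each $g\in G$, form a block $gE$ by replacing each ordinary point $x$ with $(g,x)$, except that a point in a slot marked $h$ becomes $(gh,x)$. If $E$ contains $*$, then so does $gE$, and $\eta_{gE}=g\eta_E$. The group $G$ acts by left multiplication.

\subsection*{The conditions}
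The projection of incidence graphs to the base is locally injective away from $*$. Read a cycle starting from $*$ if it passes through that point. It then projects to a closed walk without immediate reversals, which contains a cycle of the base. This proves \ref{C1}.

Condition \ref{C2} follows from \ref{B1}--\ref{B3}. For \ref{C4}, take the sheet containing the short block; it contains the blocks \ref{B4} with $h=1$.

For \ref{C3}, we first check that the ordinary points of any one layer form a connected graph. Within a sheet, twins are connected through a third point of their block, so the points of each degree are connected. The blocks \ref{B4} with $h=1$ connect each degree to degree $d$, by Lemma~\ref{lem:types}. The other blocks \ref{B4} connect the sheets.

Now let $x$ lie in layer $i$. Every block lies within two adjacent layers, so all points of layer $i+2$ are apart from $x$. Let $y$ be any ordinary point apart from $x$. As in the proof of Lemma~\ref{lem:test}, one of the four blocks \ref{B2} at $y$ has all its points apart from $x$. So $y$ is adjacent to a point of the next layer that is apart from $x$. Repeating this step, we reach layer $i+2$. This proves \ref{C3}.

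Finally, let $\tau$ be a permutation as in \ref{C5}. The components of the graph of twins are copies of our trees, so $\tau$ covers the identity of the base. Hence it takes each long block to one of its translates. Distinct translates have no ordinary point in common. So if $\tau$ fixes one ordinary point of a long block, it fixes all of them. After composing with an element of $G$, we may assume that $\tau$ fixes some point. The long blocks connect all the ordinary points, so $\tau=1$. \qed

\section{Resolution of ambiguities}\label{app:ambiguities}

We prove Proposition~\ref{prop:ambiguities}. Throughout, $vw$ is one of the products \ref{R1}--\ref{R3}, taken in either order. The supports of $v$ and $w$ together contain at most three points. If $y$ is an ordinary point apart from the support of $v$, then $vy\in K$, and (\ref{eqn:overlap}) gives
\begin{equation}\label{eqn:far}
 \phi(vw)\,y=\pm\phi(vy)\,w.
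\end{equation}

\subsection*{Constant terms}
Suppose that $\phi(vw)$ has degree 0. Choose $y$ apart from the supports of both $v$ and $w$; Lemma~\ref{lem:test} supplies such points. Then $\phi(vy)$ has degree less than $d$, so it is a scalar. Since $y$ is not in the support of $w$, (\ref{eqn:far}) gives $\phi(vw)=0$. Thus $\phi$ takes values in $V$.

\subsection*{Supports}
We claim that $\phi(vw)$ is supported on the union $Z$ of the supports of $v$ and $w$. If not, Lemma~\ref{lem:test} gives a product $\mu=y\mu'$ of points apart from $Z$ with $\phi(vw)\mu\neq0$. But $\phi(vw)\mu=\pm\phi(vy)w\mu'=0$, because $w\mu'=0$.

\subsection*{The translation}
Let $v\in V_x$, and let $y$ be an ordinary point apart from $x$. Write $\alpha(v,y)$ for the coefficient of $y$ in $\phi(vy)$. The rest of $\phi(vy)$ lies in $V_x$. If $y'$ is adjacent to $y$ in the graph of \ref{C3}, then (\ref{eqn:overlap}) becomes
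\[
 \alpha(v,y)\,yy'=\alpha(v,y')\,yy',
\]
and $yy'\neq0$ by Lemma~\ref{lem:monomials}. By \ref{C3}, $\alpha(v,y)$ is independent of $y$. It therefore defines a linear form $\alpha$ on $V$, supported in degree $r$.

The map $\partial_\alpha|K$ satisfies (\ref{eqn:overlap}), both sides being $\alpha(v)ww'$. Subtracting it, we may assume that $\alpha=0$. We must then show that $\phi=0$.

\subsection*{Factors with disjoint supports}
Call $v$ \emph{good} if $\phi(vy)=0$ for every ordinary $y$ apart from its support. If $v$ is good, then $\phi(vw)y=0$ for all such $y$ by (\ref{eqn:far}). Lemma~\ref{lem:test} then shows that the support of $\phi(vw)$ lies in that of $v$.

If $x$ and $y$ are ordinary points that are apart, the coefficients of both $x$ and $y$ in $\phi(xy)$ vanish, so $\phi(xy)=0$. Hence homogeneous combinations of ordinary points are good. If $u\in U$ and $y$ is apart from $*$, then $\phi(uy)$ is a multiple of $y$ because $y$ is good, and it is zero because $\alpha=0$. So the elements of $U$ are good as well.

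Applying this to both factors, we see that $\phi(vw)$ is supported on the intersection of the supports of $v$ and $w$. Thus $\phi$ vanishes on \ref{R1}, on \ref{R3}, and on products of twins. It takes products of two elements of $V_x$ into $V_x$.

\subsection*{Squares of ordinary points}
Write $\phi(x^2)=b_xx$. Let $x'$ be a twin of $x$, and let $y$ be a point in another slot of their block. For $v=x-x'$, both $vx$ and $vy$ lie in $K$. So
\[
 b_x\,xy=\phi(vx)\,y=\pm\phi(vy)\,x=0,
\]
and $b_x=0$.

\subsection*{Products in $U$}
Let $E$ contain $*$, and let $y$ be another point of $E$. If $u,u'\in U$ and $\eta_E(u)=0$, then $uy\in K$, so $\phi(uu')y=\pm\phi(uy)u'=0$. Hence $\eta_E(\phi(uu'))=0$. By graded commutativity, the same holds when $\eta_E(u')=0$. The bilinear form $\eta_E(\phi(uu'))$ is therefore a multiple of $\eta_E\otimes\eta_E$.

Applying this to $\eta_i$, $\eta_j$, and $\eta_i+\eta_j$ gives scalars with
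\[
 b_i\,\eta_i\otimes\eta_i+b_j\,\eta_j\otimes\eta_j=b\,(\eta_i+\eta_j)\otimes(\eta_i+\eta_j).
\]
The coefficient of $\eta_i\otimes\eta_j$ shows that $b=0$, so $b_i=b_j=0$. Since $U$ has rank at least 2, every $b_i$ vanishes, and $\phi(uu')=0$.

We have shown that $\phi$ vanishes on a spanning set of $K$, which proves Proposition~\ref{prop:ambiguities}. \qed

\end{document}
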